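\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}

\newcommand{\dif}{\mathrm{d}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\ip}[2]{\left\langle #1 , #2 \right\rangle}
\newcommand{\grad}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title{\textbf{Optimal Parallel Complexity of Logconcave Sampling under Higher-Order Smoothness}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how far derivatives beyond the gradient can speed up sampling from a density proportional to $e^{-f}$, where $f:\R^d\to\R$ is $\mu$-strongly convex with a known minimizer. If the Hessian of $f$ is $M$-Lipschitz, we sample in total variation distance using $\widetilde O\big(1+(M\sqrt d/\mu^{3/2})^{2/7}\big)$ rounds of polynomially many queries, with no dependence on the condition number. We prove a matching lower bound whenever this quantity is below $d^{1/3}$, up to logarithms. In particular, for $M=\mu=1$ the number of rounds is $\widetilde\Theta(d^{1/7})$. More generally, if the condition number is $\kappa$ and the $p$th derivative is $M$-Lipschitz, then in the same range the optimal number of rounds is
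\[
\widetilde\Theta\Big(\min\Big\{\sqrt\kappa,\ \big(Md^{(p-1)/2}/\mu^{(p+1)/2}\big)^{2/(3p+1)}\Big\}\Big).
\]
At every order of smoothness, this is the optimal rate for minimizing $f$ from distance $\sqrt{d/\mu}$.
\end{abstract}

\section{Introduction}

The cost of sampling from a strongly logconcave density $\pi\propto e^{-f}$ is usually measured by the dimension $d$ and the condition number $\kappa$ of $f$. Chen and Vempala \cite{CV19} showed that Hamiltonian Monte Carlo (HMC) with short trajectories has relaxation time $\Theta(\kappa)$ in the worst case, the rate of gradient descent. Longer trajectories improve the dependence on $\kappa$, but no gradient method removes it \cite{CDLLN24}.

The examples behind these lower bounds are Gaussians, which can be sampled after one Hessian query. In optimization this observation leads to Newton's method and its accelerated versions. Their cost is governed by how fast the Hessian varies, and their optimal rates are known at every order of smoothness \cite{MS13,ASS19,KG22}. We determine the corresponding rates for sampling. Our measure of cost is the number of sequential rounds, where each round may contain polynomially many queries.

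Our sampler applies an optimal tensor method to a random convex function. Translate and rescale so that $f$ is $1$-strongly convex with minimum $f(0)=0$, and put
\[
g(x)=f(x)-\tfrac12\norm{x}^2 .
\]
Then $g$ is convex and $g\ge g(0)=0$. For a mesh size $a\in\{\frac12,\frac14,\dots\}$, let $s=\lceil 5\log(1/a)\rceil$ and let $\cG=a\mathbb Z^2\cap[-s,s]^2$ be the square grid with nearest-neighbor edges. For $u:\cG\to\R^d$ define the Euclidean norm
\[
\norm{u}_H^2=a^2\sum_{z\in\cG}\norm{u_z}^2+\sum_{\text{edges }zz'}\norm{u_z-u_{z'}}^2 .
\]
Let $(Z_z)_{z\in\R^2}$ be the centered $\R^d$-valued Gaussian field with covariance
\begin{equation}\label{eq:cov}
\Exp\big[Z_zZ_{z'}^{\top}\big]=\frac{I}{\pi}\int_{\R^2}\frac{\cos(k\cdot(z-z'))}{(1+|k|^2)^2}\,\dif k .
\end{equation}
The function to be minimized is
\begin{equation}\label{eq:J}
J(u)=\frac12\norm{u}_H^2+a^2\sum_{z\in\cG}g(Z_z+u_z),\qquad u^*=\arg\min_u J(u).
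\end{equation}
One round of $|\cG|$ queries to $f$ gives the value and derivatives of $J$ at a point.

\bigskip
\noindent\textbf{Field minimization algorithm}

\medskip
Input: $f$ normalized as above, and an error parameter $\eps$.
\begin{enumerate}
\item Choose the mesh size $a$, a radius $R$, a tolerance $\eta$ and a noise level $\sigma$.
\item Draw $(Z_z)_{z\in\cG}$. If $\norm{Z}_H>R$, output $0$ and stop.
\item Starting from $u=0$, run a convex optimization method on $J$, in the norm $\norm{\cdot}_H$, to find $\hat u$ with $\norm{\hat u_0-u_0^*}\le\eta$.
\item Output $Z_0+\hat u_0+\sigma G$, where $G\sim N(0,I)$.
\end{enumerate}
We call $Z_0+u_0^*$ the \emph{ideal} output. Its law is close to $\pi$ because of the dimensional reduction of Parisi and Sourlas \cite{PS79}.

The grid is two-dimensional for a reason. A tensor method needs the higher derivatives of its objective to be controlled in a Euclidean norm in which the objective is strongly convex. For a sum of many copies of $g$, this requires that a step of small norm moves \emph{every} copy only a little. The mean-square norm along a Markov chain trajectory does not have this property. In two dimensions the norm $\norm{\cdot}_H$ has it, up to a logarithm, so $J$ inherits the smoothness of $f$ at all orders.

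\subsection{Preliminaries}

We write $\norm{\cdot}$ for the Euclidean norm on $\R^d$ and $|\cdot|$ for that on $\R^2$. The norm of a symmetric tensor $S$ is $\sup_{\norm{u}\le1}|S[u,\dots,u]|$. We say that $f$ is \emph{$(p,M)$-smooth} if it is $p$ times differentiable and
\[
\norm{\grad^pf(x)-\grad^pf(y)}\le M\norm{x-y}\qquad\text{for all }x,y .
\]
An $L$-smooth function is a $(1,L)$-smooth one. If $f$ is also $\mu$-strongly convex, we set
\[
\kappa=\frac L\mu,\qquad \Theta_p=\frac{M\,d^{(p-1)/2}}{\mu^{(p+1)/2}} .
\]
Both are invariant under rescaling $x$, so all proofs take $\mu=1$.

An algorithm is given these constants and the minimizer of $f$. In each \emph{round} it chooses a set of points, depending on its randomness and on earlier rounds, and receives $f,\grad f,\dots,\grad^pf$ at these points. Its \emph{width} is the largest number of points in a round. Computation between rounds is not counted.

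We write TV for total variation distance and $W_2$ for the $2$-Wasserstein distance. For a random vector $Y$, let $[Y]=(\Exp\norm{Y}^2)^{1/2}$. The letter $C$ denotes absolute constants, and $C_p$ denotes constants that depend only on $p$.

If $f$ is convex with minimum $f(0)=0$ and $X\sim\pi$, then integration by parts gives $\Exp\ip{\grad f(X)}{X}=d$. Hence
\begin{equation}\label{eq:moments}
\Exp f(X)\le d,\qquad\text{and}\qquad \Exp\norm{X}^2\le d\ \text{ if $f$ is $1$-strongly convex.}
\end{equation}
Finally, fix a smooth convex function $\chi:\R\to\R$ with $\chi(t)=0$ for $t\le0$ and $\chi(t)=t-\frac12$ for $t\ge1$. Then $0\le\chi'\le1$, all derivatives of $\chi$ are bounded, and $\chi(t)\ge t-\frac12$ everywhere.

\subsection{Related work}

The $\Theta(\kappa)$ relaxation time of \cite{CV19} concerns HMC with exact trajectories of length about $1/\sqrt L$. Random, longer trajectories accelerate the exact dynamics \cite{LW22,MSWW26}. Higher-order smoothness has been used to improve the dimension dependence of HMC \cite{MV18,LSV18,ZAC26}, but the resulting bounds remain polynomial in the condition number. For constant $\kappa$ and constant accuracy, $d^{o(1)}$ first-order queries suffice in total \cite{OAI26}, while polylogarithmically many do not \cite{ZS26}.

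Parallel samplers have been obtained by applying Picard iteration to a trajectory \cite{LSV18,SL19,ACV24}. The best published bound that we know of is the following.

\begin{thm}[{\cite[Corollary 4.3]{ZS25}}]
A $\mu$-strongly convex and $L$-smooth target with known minimizer can be sampled to TV error $\eps$ in $\widetilde O(\kappa)$ rounds of gradient queries, with width polynomial in $\kappa$, $d$ and $1/\eps$.
\end{thm}

Dogariu proved the following lower bound, and left the optimal dependence on $\kappa$ open.

\begin{thm}[{\cite{Dog26}}]\label{thm:dog}
For each fixed $\kappa>1$, a sampler of width $\mathrm{poly}(d)$ needs $\Omega_\kappa(\log d)$ rounds to reach constant TV error, even if queries return derivatives of all orders.
\end{thm}

We use several ideas from earlier work. The identity behind the algorithm is due to Parisi and Sourlas \cite{PS79}. After partial results in \cite{KLP84}, Albeverio, De Vecchi and Gubinelli \cite{ADG20} proved it in the form we need. Sampling by minimizing a randomly perturbed objective goes back at least to the Gaussian case \cite{PY10}. The exponent $2/(3p+1)$ comes from optimization \cite{MS13,ASS19,KG22}.

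Our lower bound uses a chain of hidden random directions, as in \cite{Nem94,WS16,GKNS21}, and a convex wall that masks distant queries, as in \cite{BJLLS19}. In those constructions the minimizer is hard to find. Here the minimizer is known, and the chain is pulled by the norm of a typical sample.

\subsection{Results}

Our first theorem makes no assumption on the Lipschitz constant of the gradient.

\begin{thm}\label{thm:hessian}
Let $f$ be $\mu$-strongly convex with an $M$-Lipschitz Hessian, so that $\Theta_2=M\sqrt d/\mu^{3/2}$. Let $0<\eps<1/2$ and $\ell=\log((4+\Theta_2)d/\eps)$. There is an algorithm of width $((4+\Theta_2)d/\eps)^{O(1)}$ that samples from $\pi$ with TV error at most $\eps$ in
\[
O\big((1+\Theta_2)^{2/7}\,\ell^2\big)\quad\text{rounds.}
\]
\end{thm}

It is derived from a bound that holds at every order.

\begin{thm}\label{thm:upper}
Let $p\ge2$, and let $f$ be $\mu$-strongly convex, $L$-smooth and $(p,M)$-smooth. Let $0<\eps<1/2$ and $\ell=\log(4\kappa d/\eps)$. The field minimization algorithm samples from $\pi$ with TV error at most $\eps$, using width $(\kappa d/\eps)^{O(1)}$ and at most
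\[
C_p\min\Big\{\sqrt\kappa\,\ell,\ \ \Theta_p^{2/(3p+1)}\,\ell^2+\log\ell\Big\}\quad\text{rounds.}
\]
The first bound uses only gradients and does not need $(p,M)$-smoothness.
\end{thm}

When $\Theta_p\le\ell^{-(3p+1)}$, the second bound is $O_p(\log\log(\kappa d/\eps))$. This is the analogue of the quadratic convergence of Newton's method. By Theorem~\ref{thm:dog}, it is impossible under a bound on $\kappa$ alone.

The exponents in both theorems are optimal.

\begin{thm}\label{thm:lower}
For every $p\ge2$ there is $c_p>0$ with the following property. Let $d\ge2$, $0<\mu\le L$, $M>0$, $Q\ge1$, and
\[
T=\left\lfloor c_p\min\Big\{\sqrt\kappa,\ \Theta_p^{2/(3p+1)},\ \Big(\frac{d}{\log(Qd)}\Big)^{1/3}\Big\}\right\rfloor .
\]
For every randomized algorithm of width $Q$ with fewer than $T$ rounds, there is a $\mu$-strongly convex, $L$-smooth and $(p,M)$-smooth function $f\in C^\infty$, minimized at $0$, on which the algorithm has TV error at least $0.9$. This holds even if a query reveals $f$ on an arbitrarily small neighborhood of the queried point.
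\end{thm}

Take $\mu=M=1$ and $\kappa=d$. Then the optimal number of rounds at polynomial width is $\widetilde\Theta(d^{(p-1)/(3p+1)})$, although the optimization problem is already solved. So under a Lipschitz Hessian the condition number can be removed, and the price is exactly $d^{1/7}$ up to logarithms. The table compares the bounds, without logarithmic factors.

\begin{center}
{\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c}
\hline
reference & smoothness assumed & rounds\\
\hline
\cite{ACV24,ZS25} & gradient & $\le\kappa$\\
Theorem~\ref{thm:hessian} & Hessian only & $\le1+\Theta_2^{2/7}$\\
Theorem~\ref{thm:upper} & gradient and order $p$ & $\le1+\min\{\sqrt\kappa,\Theta_p^{2/(3p+1)}\}$\\
Theorem~\ref{thm:lower} & gradient and order $p$ & $\ge\min\{\sqrt\kappa,\Theta_p^{2/(3p+1)},d^{1/3}\}$\\
\hline
\end{tabular}}
\end{center}

The results have two limits. First, the upper bounds count rounds, and the width is a large polynomial that we have not optimized. Theorem~\ref{thm:lower} also applies to sequential algorithms ($Q=1$), but we do not match it in total queries. Second, the bounds match only up to about $d^{1/3}$ rounds. For $p=2$ this covers $M/\mu^{3/2}\le d^{2/3}$, up to logarithms.

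\section{Convergence of the ideal sampler}

In this section we show that the ideal output is close to $\pi$. We start from the continuum identity, in which $\Delta$ is the Laplacian on $\R^2$ and $\xi$ is a vector of $d$ independent white noises on $\R^2$.

\begin{thm}[{\cite[Theorem 4]{ADG20}}]\label{thm:ADG}
Let $g:\R^d\to\R$ be smooth, convex and nonnegative, with bounded Hessian. Then the equation
\begin{equation}\label{eq:spde}
(1-\Delta)\phi+\grad g(\phi)=\sqrt{4\pi}\,\xi
\end{equation}
has a continuous solution $\phi:\R^2\to\R^d$, measurable with respect to $\xi$, such that for every $z\in\R^2$ the vector $\phi(z)$ has density proportional to $e^{-\norm{x}^2/2-g(x)}$.
\end{thm}

This is the cited theorem with mass $m=1$ and potential $V(y)=1+g(\sqrt{4\pi}\,y)/(4\pi)$, after multiplying the solution by $\sqrt{4\pi}$. We need a finite version with explicit dependence on $\kappa$ and $d$.

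\begin{lemma}[Ideal output]\label{lem:ideal}
Let $f$ be $1$-strongly convex and $\kappa$-smooth, with minimum $f(0)=0$. Then the law $\nu$ of $Z_0+u_0^*$ satisfies
\[
W_2(\nu,\pi)\le C\kappa^2\sqrt d\;a^{1/3}.
\]
\end{lemma}

\begin{proof}
Let $(\cL u)_z=a^{-2}\sum_{z'\sim z}(u_z-u_{z'})$, where $z'$ ranges over the neighbors of $z$ in $\cG$. Define the residual
\[
\cR(u)=(I+\cL)u+\grad g(Z+u).
\]
Since $\partial J/\partial u_z=a^2\cR(u)_z$, we have $\cR(u^*)=0$. The matrix $(I+\cL)^{-1}$ has nonnegative entries, and its rows sum to one. Let $P$ be the probability vector given by its row at the origin.

We first show that for all $u,v:\cG\to\R^d$,
\begin{equation}\label{eq:stability}
\norm{u_0-v_0}\le\sum_{z\in\cG}P(z)\norm{\cR(u)_z-\cR(v)_z}.
\end{equation}
Put $e=u-v$ and $n_z=\norm{e_z}$. If $e_z\ne0$, take the inner product of $\cR(u)_z-\cR(v)_z$ with $e_z/n_z$. The terms involving $\grad g$ contribute a nonnegative amount, because $g$ is convex. Also $\ip{e_{z'}}{e_z/n_z}\le n_{z'}$. Therefore
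\[
((I+\cL)n)_z\le\norm{\cR(u)_z-\cR(v)_z}.
\]
If $e_z=0$, the left side is nonpositive and the inequality still holds. Applying $(I+\cL)^{-1}$ gives \eqref{eq:stability}.

Next we show that $P$ puts little mass on the set $\partial\cG$ of vertices with fewer than four neighbors. Let $w(z)=\cosh(z_1/2)+\cosh(z_2/2)$. At an interior vertex,
\[
(\cL w)_z=-a^{-2}\big(2\cosh(a/2)-2\big)w(z)\ge-w(z)/2 .
\]
At a boundary vertex, each missing neighbor has a larger value of $w$, so omitting it only increases $(\cL w)_z$. Thus $(I+\cL)w\ge w/2$ on all of $\cG$, and $\sum_zP(z)w(z)\le2w(0)=4$. Since $w\ge e^{s/2}/2$ on $\partial\cG$,
\begin{equation}\label{eq:boundary}
P(\partial\cG)\le8e^{-s/2}\le8a^{5/2}.
\end{equation}

Assume for now that $g$ is smooth, and let $\phi$ be as in Theorem~\ref{thm:ADG}. The field $\sqrt{4\pi}\,(1-\Delta)^{-1}\xi$ has covariance \eqref{eq:cov}, so we may take it as $Z$. Put $h=\phi-Z$. Its restriction to the grid nearly solves the discrete problem.

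\begin{claim}[Residual bound]\label{claim:residual}
For every $z\in\cG$ we have $[\cR(h)_z]\le10a^{-2}\kappa\sqrt d$. For $z\notin\partial\cG$ we have
\[
[\cR(h)_z]\le C\kappa^2\sqrt d\;a^{1/2}\log(e/a).
\]
\end{claim}

\noindent We prove the claim in Section~\ref{sec:claim}. Apply \eqref{eq:stability} to $u^*$ and $h$. Minkowski's inequality, the claim and \eqref{eq:boundary} give
\[
[Z_0+u_0^*-\phi(0)]=[u_0^*-h(0)]\le C\kappa^2\sqrt d\,a^{1/2}\log(e/a)+80\kappa\sqrt d\,a^{1/2}\le C\kappa^2\sqrt d\,a^{1/3}.
\]
Since $\phi(0)\sim\pi$, this proves the lemma for smooth $g$.

In general, convolve $g$ with a smooth probability density supported in the ball of radius $\tau$, and subtract the tangent plane at $0$. The resulting function $g_\tau$ satisfies the same hypotheses, and $\norm{\grad g_\tau-\grad g}\le2\kappa\tau$ everywhere. By \eqref{eq:stability}, replacing $g$ by $g_\tau$ moves $u^*_0$ by at most $2\kappa\tau$. As $\tau\to0$, the target densities converge pointwise under a common Gaussian bound, and hence in $W_2$. So the estimate passes to the limit.
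\end{proof}

\subsection{Proof of Claim~\ref{claim:residual}}\label{sec:claim}

Let $K$ be the Green function of $1-\Delta$ on $\R^2$, which is $K_0(|y|)/(2\pi)$ for the modified Bessel function $K_0$. We use its standard properties. It is positive, decays exponentially and has integral one. Its gradient is integrable. It satisfies $K(y)\le C\log(e/|y|)$ for $|y|\le3/2$, and $\norm{\grad^4K(y)}\le C|y|^{-4}$ for all $y\ne0$.

\begin{proof}[Proof of Claim~\ref{claim:residual}]
Put $F(z)=\grad g(\phi(z))$. Since $\grad g$ is $\kappa$-Lipschitz and vanishes at $0$, \eqref{eq:moments} gives $[F(z)]\le\kappa\sqrt d$ for all $z$.

By \eqref{eq:spde}, the function $h+K*F$ is annihilated by $1-\Delta$. Its expected norm is bounded uniformly in $z$, so it is almost surely a tempered distribution, and therefore zero. Thus $h=-K*F$, and Minkowski's inequality gives
\[
[h(z)]\le\kappa\sqrt d,\qquad [h(z+y)-h(z)]\le C\kappa\sqrt d\,|y| .
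\]
The first statement of the claim follows, because $\cR(h)=(I+\cL)h+F$ and the absolute row sums of $I+\cL$ are at most $1+8a^{-2}$.

From \eqref{eq:cov} and $1-\cos t\le\min\{2,t^2\}$ we get
\begin{equation}\label{eq:Z}
[Z_z]^2=d,\qquad [Z_{z+y}-Z_z]^2\le Cd\,|y|^2\log(e/|y|)\quad\text{for }0<|y|\le1 .
\end{equation}
Since $F=\grad g(Z+h)$, we conclude that
\begin{equation}\label{eq:holder}
[F(z+y)-F(z)]\le C\kappa^2\sqrt d\,|y|^{1/2}
\end{equation}
for $|y|\le1$. For $|y|>1$ the same bound follows from $[F]\le\kappa\sqrt d$.

Let $\Delta_a$ be the five-point Laplacian with spacing $a$, and put $\Xi=(1-\Delta_a)K$. This kernel is integrable with integral one. At an interior vertex we have $\cL=-\Delta_a$, so
\[
\cR(h)_z=F(z)-(\Xi*F)(z)=\int_{\R^2}\Xi(y)\big(F(z)-F(z-y)\big)\,\dif y .
\]
By \eqref{eq:holder}, it remains to show that $\int|\Xi(y)|\,|y|^{1/2}\,\dif y\le Ca^{1/2}\log(e/a)$. Near the origin,
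\[
\int_{|y|\le2a}|\Xi|\le9a^{-2}\int_{|y|\le3a}K\le C\log(e/a),
\]
which gives a contribution of the required size. For $|y|>2a$ we have $K=\Delta K$, so $\Xi=(\Delta-\Delta_a)K$. Taylor's theorem then gives $|\Xi(y)|\le Ca^2|y|^{-4}$. This region contributes at most $Ca^2\int_{2a}^\infty t^{-5/2}\,\dif t\le Ca^{1/2}$.
\end{proof}

\section{Lower bound}

In this section we prove Theorem~\ref{thm:lower}. We may assume $T\ge1$. By taking $c_p$ small, we may also assume that $d$ exceeds any given constant and that $T\le d/2$. Set
\[
A=\frac{\sqrt d}{100\sqrt T},\qquad \delta=\frac{A}{100T},\qquad \lambda=\frac{5d}{A},\qquad \Gamma=4\lambda\sqrt T,\qquad D=2\Gamma\sqrt d .
\]
Then $\lambda=500\sqrt{dT}$ and $\delta=10^{-4}\sqrt d\,T^{-3/2}$. The definition of $T$ gives
\begin{equation}\label{eq:delta}
\delta^2\ge10^{-8}c_p^{-3}\log(Qd).
\end{equation}

Let $\rho(x)=\sqrt{d+\norm{x}^2}-\sqrt d$. This function is convex and $1$-Lipschitz. It satisfies $\norm{x}-\sqrt d\le\rho(x)\le\norm{x}$ and $\norm{\grad^k\rho}\le C_kd^{-(k-1)/2}$. Given orthonormal vectors $v_1,\dots,v_T$, define
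\[
\alpha_0(x)=\frac{A}{\sqrt d}\,\rho(x),\qquad \alpha_j(x)=\ip{v_j}{x}\quad(1\le j\le T).
\]
For $1\le r\le T$, let
\begin{gather*}
\Phi_r=\lambda\delta\sum_{j=1}^r\chi\Big(\frac{\alpha_{j-1}-\alpha_j}{\delta}-1\Big),\qquad W=2\Gamma\,(\rho-2\sqrt d),\\
f_r=\frac12\norm{x}^2+\Phi_r+D\,\chi\Big(\frac{W-\Phi_r}{D}\Big).
\end{gather*}
The hard function is $f=f_T$. Note that $f_r$ depends only on $v_1,\dots,v_r$. The $j$th term of $\Phi_r$ penalizes $\alpha_j$ for lagging more than $\delta$ behind $\alpha_{j-1}$. At the origin no term is active. At a typical sample $\alpha_0$ is of order $A$, and it pulls the whole chain along.

\begin{lemma}\label{lem:class}
The function $f$ is smooth, $1$-strongly convex and minimized at $0$. It is $CT^2$-smooth and $(p,\,C_pT^{(3p+1)/2}d^{-(p-1)/2})$-smooth. Moreover, $f_r=\frac12\norm{x}^2+\Phi_r$ when $\norm{x}\le2\sqrt d$, and $f_r=\frac12\norm{x}^2+W-D/2$ when $\norm{x}\ge8\sqrt d$.
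\end{lemma}

\begin{proof}
Each $\alpha_{j-1}-\alpha_j$ is convex, and $\chi$ is convex and nondecreasing, so $\Phi_r$ is convex. The map $(t,t')\mapsto t+D\chi((t'-t)/D)$ is convex and nondecreasing in both variables. Hence $f$ is $1$-strongly convex. Near the origin it equals $\norm{x}^2/2$.

For a unit vector $u$ we have $\sum_{j\ge2}\ip{v_{j-1}-v_j}{u}^2\le4$. For the remaining term of $\Phi_r$, we have $\norm{\grad(\alpha_0-\alpha_1)}\le2$ and $\norm{\grad^k(\alpha_0-\alpha_1)}\le C_k\delta^{1-k}$, because $\delta\le\sqrt d$. The chain rule therefore gives
\[
\norm{\grad\Phi_r}\le\lambda(2+2\sqrt T)\le\Gamma,\qquad \norm{\grad^k\Phi_r}\le C_k\lambda\delta^{1-k}\quad(k\ge2).
\]
In particular $0\le\Phi_r\le\Gamma\norm{x}$. So $W-\Phi_r\le0$ when $\norm{x}\le2\sqrt d$, and $W-\Phi_r\ge\Gamma(\norm{x}-6\sqrt d)\ge D$ when $\norm{x}\ge8\sqrt d$. This proves the two formulas for $f_r$.

It remains to differentiate $D\chi(y)$, where $y=(W-\Phi_T)/D$. Since $\delta\sqrt T\le\sqrt d$, the bounds on $\rho$ and $\Phi_T$ give
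\[
D\norm{\grad^ky}\le C_k\lambda\delta^{1-k}\quad(k\ge2),\qquad \norm{\grad^ky}\le C_kd^{-1/2}\delta^{1-k}\quad(k\ge1).
\]
Expand $\grad^k(D\chi(y))$ by the chain rule, for $k\ge2$. The term with a single derivative of $y$ as a factor is bounded by the first estimate. By the second, a term with $m\ge2$ such factors has norm at most
\[
C_kDd^{-m/2}\delta^{m-k}\le C_kDd^{-1}\delta^{2-k}\le C_k\lambda\delta^{1-k}.
\]
Thus the $k$th derivative of $f-\frac12\norm{x}^2$ has norm at most $C_k\lambda\delta^{1-k}\le C_kT^{(3k-2)/2}d^{-(k-2)/2}$. Take $k=2$ and $k=p+1$.
\end{proof}

The next lemma says that a typical sample is correlated with the last hidden direction.

\begin{lemma}\label{lem:typical}
The set $S=\{x:\norm{x}\le8\sqrt d,\ \alpha_T(x)\ge\delta/2\}$ has $\pi(S)\ge0.97$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the standard Gaussian measure and let $\Psi=f-\frac12\norm{x}^2\ge\Phi_T\ge0$. Then $\pi=e^{-\Psi}\gamma/\mathcal Z$ for a normalizing constant $\mathcal Z$.

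We first bound $\mathcal Z$ from below. The symmetric set
\[
E=\{x:\norm{x}\le\tfrac32\sqrt d,\ |\ip{v_j}{x}|\le\delta/2\text{ for all }j\}
\]
has $\gamma(E)\ge1-\frac49-2Te^{-\delta^2/8}\ge\frac12$, by \eqref{eq:delta}. Let $b=2A\sum_jv_j$, so that $\norm{b}=\sqrt d/50$. On $b+E$ we have $\norm{x}\le2\sqrt d$, $\alpha_0\le2A$, and $|\alpha_j-2A|\le\delta/2$ for $j\ge1$. Hence $\Psi=0$ there. By the symmetry of $E$ and Jensen's inequality,
\[
\mathcal Z\ge\gamma(b+E)\ge e^{-\norm{b}^2/2}\gamma(E)\ge\tfrac12e^{-d/5000}.
\]

Now suppose that $\norm{x}\ge\frac34\sqrt d$ and $\alpha_T(x)<\delta/2$. Then $\alpha_0(x)\ge A/4$. Using $\chi(t)\ge t-\frac12$ and telescoping,
\[
\Psi(x)\ge\lambda\big(\alpha_0-\alpha_T-\tfrac32T\delta\big)\ge\lambda(A/4-2T\delta)\ge d .
\]
The Chernoff bound gives $\gamma(\norm{x}<\frac34\sqrt d)\le e^{-d/20}$. Therefore, for large $d$,
\[
\pi(\alpha_T<\delta/2)\le2e^{d/5000}\big(e^{-d/20}+e^{-d}\big)\le0.01 .
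\]
Finally, $\pi(\norm{x}>8\sqrt d)\le1/64$ by \eqref{eq:moments}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For small $c_p$, Lemma~\ref{lem:class} shows that $f$ is $L$-smooth and $(p,M)$-smooth. Choose $v_1,\dots,v_T$ as a uniformly random orthonormal frame, and condition on the randomness of the algorithm. Pad the algorithm to $T-1$ rounds, and regard its output as a query in round $T$.

Consider an auxiliary run in which round $r$ is answered using $f_r$. The queries in round $r$ then depend only on $v_1,\dots,v_{r-1}$. Given these vectors, each $v_j$ with $j\ge r$ is uniform on the unit sphere of a subspace of dimension at least $d/2$. So for a query $x$ in round $r$ with $\norm{x}\le8\sqrt d$, concentration on the sphere gives
\[
\Pr\big(|\ip{v_j}{x}|\ge\delta/2\big)\le2e^{-\delta^2/1024}.
\]
There are at most $QT^2$ such pairs $(x,j)$ over all rounds. By \eqref{eq:delta}, with probability at least $0.99$ none of these events occurs. Suppose that this is the case.

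Let $x$ be a query in round $r$. If $\norm{x}\le8\sqrt d$, then $\alpha_{j-1}(x)-\alpha_j(x)<\delta$ for all $j>r$, so $\Phi_T=\Phi_r$ near $x$. If $\norm{x}>8\sqrt d$, then Lemma~\ref{lem:class} gives $f_T=f_r$ near $x$. In both cases $f$ and $f_r$ give the same answer. By induction on $r$, the true run coincides with the auxiliary run, and its output lies outside $S$.

Averaging over the randomness of the algorithm, we find a frame for which the output lies in $S$ with probability at most $0.01$. By Lemma~\ref{lem:typical}, the TV error for this frame is at least $0.96$.
\end{proof}

\section{Convergence rate of the implemented sampler}

We now count the rounds needed to minimize $J$, and prove Theorems~\ref{thm:upper} and~\ref{thm:hessian}. We use the optimal tensor method of Kovalev and Gasnikov, whose cost does not depend on the dimension.

\begin{thm}[{\cite[Theorem 5]{KG22}}]\label{thm:tensor}
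Let $p\ge2$, and let $J$ be a convex $(p,M')$-smooth function on a Euclidean space. Given a point within distance $R$ of a minimizer, one can find $u$ with $J(u)-\min J\le\zeta$ using at most
\[
C_p\Big(1+\big(M'R^{p+1}/\zeta\big)^{2/(3p+1)}\Big)
\]
evaluations of $J,\grad J,\dots,\grad^pJ$.
\end{thm}

The next lemma shows that \eqref{eq:J} has the same parameters as the problem of minimizing $f$ from distance $\sqrt d$, up to logarithms.

\begin{lemma}\label{lem:inherit}
Let $f$ be $1$-strongly convex and $\kappa$-smooth, with minimum $f(0)=0$. There is $\Lambda\le C\log(1/a)$ such that the following hold in the norm $\norm{\cdot}_H$.
\begin{enumerate}
\item $\norm{u_z}\le\Lambda\norm{u}_H$ for all $u$ and all $z\in\cG$.
\item $J$ is $1$-strongly convex and $\kappa$-smooth. If $f$ is $(p,M)$-smooth with $p\ge2$, then $J$ is $(p,M\Lambda^{p-1})$-smooth.
\item $\norm{u^*}_H\le\norm{Z}_H$. For $t\ge1$, with probability at least $1-e^{-t}$ we have $\norm{Z}_H^2\le Ctd\log^3(1/a)$.
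\end{enumerate}
\end{lemma}

\begin{proof}
For part 1, write $a=2^{-n}$. Since $s\ge1$, the grid contains nested square blocks $B_0\subset\dots\subset B_n$ with corner $z$, where $B_j$ has $2^j\times2^j$ vertices. Let $m_j$ be the average of $u$ over $B_j$. The Poincar\'e inequality for a square grid gives
\[
\norm{m_j-m_{j+1}}^2\le4^{-j}\sum_{z'\in B_{j+1}}\norm{u_{z'}-m_{j+1}}^2\le C\sum_{\text{edges }z'z''}\norm{u_{z'}-u_{z''}}^2\le C\norm{u}_H^2 .
\]
Also $m_0=u_z$ and $\norm{m_n}^2\le a^2\sum_{z'}\norm{u_{z'}}^2\le\norm{u}_H^2$. The triangle inequality gives part 1.

The first statement of part 2 holds because $g$ is convex and $(\kappa-1)$-smooth, and $a^2\sum_z\norm{u_z}^2\le\norm{u}_H^2$. For $p\ge2$, quadratic terms do not affect differences of $p$th derivatives. So if $\norm{w}_H\le1$, then
\begin{align*}
\big|\big(\grad^pJ(u)-\grad^pJ(v)\big)[w,\dots,w]\big|
&\le Ma^2\sum_z\norm{u_z-v_z}\norm{w_z}^p\\
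&\le M\Lambda^{p-1}a^2\sum_z\norm{u_z-v_z}\norm{w_z}\le M\Lambda^{p-1}\norm{u-v}_H ,
\end{align*}
by part 1 and the Cauchy--Schwarz inequality.

For part 3, $g\ge g(0)=0$ implies
\[
\tfrac12\norm{u^*}_H^2\le J(u^*)\le J(-Z)=\tfrac12\norm{Z}_H^2 .
\]
The grid has at most $9s^2/a^2$ vertices and twice as many edges. Hence \eqref{eq:Z} gives
\[
\Exp\norm{Z}_H^2\le Cs^2d\log(e/a)\le Cd\log^3(1/a).
\]
Any nonnegative quadratic form $q$ in a centered Gaussian vector satisfies $\Exp\exp(q/(4\Exp q))\le e^{1/2}$, as one sees by diagonalizing it. Markov's inequality now gives the tail bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Set $\sigma=\eps/(2\kappa\sqrt d)$ and $\eta=\eps\sigma/4$. Let $a$ be the largest admissible mesh size for which the bound in Lemma~\ref{lem:ideal} is at most $\eta$. Then $\log(1/a)=O(\ell)$, $\Lambda=O(\ell)$ and $|\cG|=(\kappa d/\eps)^{O(1)}$. By Lemma~\ref{lem:inherit}, we can choose $R=C\sqrt d\,\ell^2$ so that $\Pr(\norm{Z}_H>R)\le\eps/4$.

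\emph{Accuracy.} Let $Y=Z_0+u_0^*$ and $X\sim\pi$. Two Gaussians with covariance $\sigma^2I$ and means $x,y$ are within $\norm{x-y}/\sigma$ in TV. So the output is within $\eps/4+\eta/\sigma$ of $Y+\sigma G$ in TV. By Lemma~\ref{lem:ideal}, $Y+\sigma G$ is within $\eta/\sigma$ of $X+\sigma G$. Translating $\pi$ by a vector $b$ changes it by at most $\frac12\Exp|\ip{\grad f(X)}{b}|$ in TV. Taking $b=\sigma G$ and using \eqref{eq:moments}, we see that $X+\sigma G$ is within $\sigma\kappa\sqrt d/2$ of $X$. The four errors sum to $\eps$.

\emph{Rounds.} In step 3 we have $\norm{u^*}_H\le R$, and it suffices to reach $\norm{\hat u-u^*}_H\le\eta/\Lambda$. By Lemma~\ref{lem:inherit}, Nesterov's accelerated gradient method \cite{Nes04} does so with $O(\sqrt\kappa\log(\kappa R\Lambda/\eta))=O(\sqrt\kappa\,\ell)$ gradients of $J$. This is the first bound.

For the second, we restart the method of Theorem~\ref{thm:tensor} with $M'=M\Lambda^{p-1}$. Suppose that the current point is within $R_k$ of $u^*$, where $R_0=R$. Put
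\[
\beta_k=M'R_k^{p-1},\qquad \theta_k=\min\{1/2,\sqrt{\beta_k}\},
\]
and run the method with $\zeta=\theta_k^2R_k^2/2$. By strong convexity, the new point is within $R_{k+1}=\theta_kR_k$ of $u^*$.

While $\beta_k>1/4$, a run costs at most $C_p\beta_k^{2/(3p+1)}$ evaluations, and $\beta_{k+1}\le\beta_k/2$. These runs cost at most $C_p\beta_0^{2/(3p+1)}$ in total. Once $\beta_k\le1/4$, a run costs at most $C_p$ evaluations, and $\beta_{k+1}\le\beta_k^{3/2}$. From then on $\theta_k$ decreases doubly exponentially, so $O(\log\log(R\Lambda/\eta))=O(\log\ell)$ further runs suffice. Finally,
\[
\beta_0=M(\Lambda R)^{p-1}\le\Theta_p\,(C\ell^3)^{p-1},
\]
and $6(p-1)/(3p+1)\le2$. Each evaluation of $J$ and its derivatives takes one round, so the second bound follows.
\end{proof}

\subsection{Removing the condition number}

To prove Theorem~\ref{thm:hessian}, we rescale the very stiff directions and modify the potential far from the origin. This makes the condition number polynomial in $\Theta_2$ and $1/\eps$, while nearly preserving the other parameters.

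\begin{proof}[Proof of Theorem~\ref{thm:hessian}]
As before, let $\mu=1$ and let $f$ have minimum $f(0)=0$. Use one round to obtain $H_0=\grad^2f(0)$. Put
\[
r=\sqrt{128d/\eps},\qquad B=1+Mr,\qquad U=\min\{I,BH_0^{-1}\}^{1/2},\qquad \tilde f(y)=f(Uy),
\]
where the minimum is taken eigenvalue by eigenvalue. Since $\norm{U}\le1$, the function $\tilde f$ is convex and $(2,M)$-smooth.

For $\norm{y}\le r$, the matrix $\grad^2f(Uy)$ dominates both $H_0-MrI$ and $I$. Averaging these bounds with weights $1/(2B)$ and $1-1/(2B)$ gives $\grad^2f(Uy)\succeq H_0/(2B)+I/2$. Multiplying by $U$ on both sides, and using $\grad^2\tilde f(0)\preceq BI$ for the upper bound, we get
\[
\tfrac12I\preceq\grad^2\tilde f(y)\preceq2BI\qquad\text{for }\norm{y}\le r .
\]

Let $W(y)=8B(\norm{y}^2-r^2/16)$ and $D=Br^2$, and define
\[
\hat f=\begin{cases}\tilde f+D\,\chi\big((W-\tilde f)/D\big)&\text{if }\norm{y}\le r,\\ W-D/2&\text{if }\norm{y}>r.\end{cases}
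\]
On the ball of radius $r$ we have $0\le\tilde f\le B\norm{y}^2$. So $\hat f=\tilde f$ for $\norm{y}\le r/4$. For $r/2\le\norm{y}\le r$ we have $W-\tilde f\ge D$, so the two formulas agree there. Inside the ball,
\[
\grad^2\hat f=(1-\chi')\grad^2\tilde f+16B\chi' I+\chi''\,\frac{vv^\top}{D},\qquad v=\grad(W-\tilde f),
\]
where $\chi'$ and $\chi''$ are evaluated at $(W-\tilde f)/D$. The vector field $v$ is $18B$-Lipschitz and has norm at most $18Br$. Hence $\chi'$ and $\chi''$ are $(C/r)$-Lipschitz functions of $y$, while $vv^\top/D$ has norm at most $CB$ and is $(CB/r)$-Lipschitz.

It follows that, on all of $\R^d$, the function $\hat f$ is $\frac12$-strongly convex, $CB$-smooth and $(2,C(M+1/r))$-smooth, with minimizer $0$. Its condition number is $O(B)=O((1+\Theta_2)/\sqrt\eps)$, and its parameter $\Theta_2$ is at most $C(1+M\sqrt d)$. A query to $\hat f$ takes at most one query to $f$.

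Both $\tilde f$ and $\hat f$ are convex, vanish at $0$, and are at least $r^2/64$ on the sphere of radius $r/4$, hence also outside it. By \eqref{eq:moments} and Markov's inequality, each of the two densities has mass at most $64d/r^2=\eps/2$ outside that sphere. They are proportional inside it, so their TV distance is at most $\eps/2$. Apply Theorem~\ref{thm:upper} to $\hat f$ with $p=2$ and error $\eps/2$, and multiply the output by $U$. The result is within $\eps$ of $\pi$ in TV, with the stated width and number of rounds.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADG20} S.~Albeverio, F.~C. De~Vecchi and M.~Gubinelli. Elliptic stochastic quantization. \emph{Annals of Probability}, 2020. arXiv:1812.04422.

\bibitem{ACV24} N.~Anari, S.~Chewi and T.-D. Vuong. Fast parallel sampling under isoperimetry. \emph{COLT}, 2024. arXiv:2401.09016.

\bibitem{ASS19} Y.~Arjevani, O.~Shamir and R.~Shiff. Oracle complexity of second-order methods for smooth convex optimization. \emph{Mathematical Programming}, 2019.

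\bibitem{BJLLS19} S.~Bubeck, Q.~Jiang, Y.~T. Lee, Y.~Li and A.~Sidford. Complexity of highly parallel non-smooth convex optimization. \emph{NeurIPS}, 2019.

\bibitem{CV19} Z.~Chen and S.~S. Vempala. Optimal convergence rate of Hamiltonian Monte Carlo for strongly logconcave distributions. \emph{RANDOM}, 2019.

\bibitem{CDLLN24} S.~Chewi, J.~de~Dios~Pont, J.~Li, C.~Lu and S.~Narayanan. Query lower bounds for log-concave sampling. \emph{Journal of the ACM}, 2024. arXiv:2304.02599.

\bibitem{Dog26} E.~Dogariu. Sharp lower bounds for parallel log-concave sampling. arXiv:2611.15849, 2026.

\bibitem{GKNS21} A.~Garg, R.~Kothari, P.~Netrapalli and S.~Sherif. Near-optimal lower bounds for convex optimization for all orders of smoothness. \emph{NeurIPS}, 2021.

\bibitem{KLP84} A.~Klein, L.~J. Landau and J.~F. Perez. Supersymmetry and the Parisi--Sourlas dimensional reduction: a rigorous proof. \emph{Communications in Mathematical Physics}, 1984.

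\bibitem{KG22} D.~Kovalev and A.~Gasnikov. The first optimal acceleration of high-order methods in smooth convex optimization. \emph{NeurIPS}, 2022. arXiv:2205.09647.

\bibitem{LSV18} Y.~T. Lee, Z.~Song and S.~S. Vempala. Algorithmic theory of ODEs and sampling from well-conditioned logconcave densities. arXiv:1812.06243, 2018.

\bibitem{LW22} J.~Lu and L.~Wang. On explicit $L^2$-convergence rate estimate for piecewise deterministic Markov processes in MCMC algorithms. \emph{Annals of Applied Probability}, 2022.

\bibitem{MV18} O.~Mangoubi and N.~K. Vishnoi. Dimensionally tight bounds for second-order Hamiltonian Monte Carlo. \emph{NeurIPS}, 2018. arXiv:1802.08898.

\bibitem{MSWW26} S.~Mitra, V.~Srinivasan, X.~Wang and A.~Wibisono. Accelerated mixing time of randomized Hamiltonian Monte Carlo. arXiv:2607.12902, 2026.

\bibitem{MS13} R.~D.~C. Monteiro and B.~F. Svaiter. An accelerated hybrid proximal extragradient method for convex optimization and its implications to second-order methods. \emph{SIAM Journal on Optimization}, 2013.

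\bibitem{Nem94} A.~Nemirovski. On parallel complexity of nonsmooth convex optimization. \emph{Journal of Complexity}, 1994.

\bibitem{Nes04} Y.~Nesterov. \emph{Introductory Lectures on Convex Optimization}. Kluwer, 2004.

\bibitem{OAI26} OpenAI. Subpolynomial query complexity for well-conditioned log-concave sampling. Preprint, \url{github.com/openai/math}, 2026.

\bibitem{PY10} G.~Papandreou and A.~L. Yuille. Gaussian sampling by local perturbations. \emph{NeurIPS}, 2010.

\bibitem{PS79} G.~Parisi and N.~Sourlas. Random magnetic fields, supersymmetry, and negative dimensions. \emph{Physical Review Letters}, 1979.

\bibitem{SL19} R.~Shen and Y.~T. Lee. The randomized midpoint method for log-concave sampling. \emph{NeurIPS}, 2019. arXiv:1909.05503.

\bibitem{WS16} B.~Woodworth and N.~Srebro. Tight complexity bounds for optimizing composite objectives. \emph{NeurIPS}, 2016.

\bibitem{ZAC26} M.~S. Zhang, J.~M. Altschuler and S.~Chewi. Algorithmic warm starts for Hamiltonian Monte Carlo. arXiv:2603.22741, 2026.

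\bibitem{ZS25} H.~Zhou and M.~Sugiyama. Parallel simulation for log-concave sampling and score-based diffusion models. \emph{ICML}, 2025.

\bibitem{ZS26} H.~Zhou and T.~Suzuki. Towards the query complexity of sampling under strong log-concavity and log-Sobolev inequalities. arXiv:2611.05813, 2026.

\end{thebibliography}

\end{document}
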